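# The gap of loneliness is at least 0.525/n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for large $n$, any $n$ nonzero speeds admit a time at which every runner is at distance at least $0.525/n$ from the origin. We also prove the bound $(3/4-\varepsilon)/n$ for every set of integer speeds that does not have a positive proportion of its elements in a homogeneous arithmetic progression of length $O(n)$.

## 1. Introduction

For a finite set $V$ of positive integers put
$$\mathrm{ML}(V)=\max_{t\in\mathbb R}\min_{v\in V}\|tv\|,\qquad \delta_n=\inf_{|V|=n}\mathrm{ML}(V).$$
Allowing arbitrary nonzero real speeds does not change $\delta_n$, because the closure of their orbit in $\mathbb R^n/\mathbb Z^n$ contains the orbit of a vector of nonzero integers. The Lonely Runner Conjecture of Wills and Cusick asserts that $\delta_n=1/(n+1)$. The union bound gives $\delta_n\ge 1/(2n)$, and this has been improved as follows.

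| Authors | Lower bound for $\delta_n$ |
|---|---|
| Chen [4] | $1/(2n-1+\frac1{2n-3})$ |
| Perarnau and Serra [10] | $1/(2n-2+o(1))$ |
| Tao [11] | $\frac1{2n}+\frac{c\log n}{n^2(\log\log n)^2}$ |
| Bedert [2] | $\frac1{2n}+n^{-5/3-o(1)}$ |
| Hu and Jing [8] | $\frac{1+c}{2n}$ for some absolute $c>0$ |

I know the preprint [8] only through Beker's account [3], where $c$ is an unspecified absolute constant. Nothing from it is used here. Our main result gives the explicit value $c=1/20$.

**Theorem 1.** For all sufficiently large $n$,
$$\delta_n\ge \frac{21}{40\,n}=\frac{0.525}{n}.$$

Outside one structured family of sets, we close half of the gap between the union bound and the conjecture.

**Theorem 2.** For every $\varepsilon>0$ there is an integer $K$ with the following property. If $|V|=n\ge K$ and $\mathrm{ML}(V)\le(3/4-\varepsilon)/n$, then some progression $\{L,2L,\dots,KnL\}$ contains at least $n/K$ elements of $V$.

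We do not compute the threshold for $n$ in Theorem 1 or the constant $K$ in Theorem 2.

**Method.** If $\mathrm{ML}(V)\le\delta$, then the intervals of radius $\delta/v$ centred at the points $j/v$ cover $\mathbb R$. An economical cover has many pairs of intervals that nearly abut (§2). The number of abutting pairs and the number of overlapping pairs obey a joint upper bound (§3). The main task is to show that many pairs overlap. For this we test the cover at fractions whose denominators need not belong to $V$ (§5). These denominators come from a structure theorem (§4).

Exact pair counts of this kind go back to Alon and Ruzsa [1] and to [10]. Keeping only the longest interval at each centre also appears in [3]. Section 4 adapts the method of Koukoulopoulos and Maynard [9] in the form given by Green and Walker [7].

## 2. Pairs of intervals

Fix $\lambda\in[1,3/2]$. Let $|V|=n\ge 2$ and $\delta=\lambda/(2n)$. A *$v$-interval* is a closed interval of radius $\delta/v$ centred at a point of $\frac1v\mathbb Z$. We say that $V$ *covers* if $\mathrm{ML}(V)\le\delta$. All counts and lengths on $\mathbb R$ are taken per unit period.

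### Boxes

Give $(\mathbb Q/\mathbb Z)\times\mathbb R$ the product $\mu$ of counting measure and Lebesgue measure. For any positive integer $v$ let
$$B_v=\{(x,u): vx=0,\ |u|\le\delta/v\}.$$
The point $(x,u)$ represents the time $x+u$ together with the centre $x$. Writing $H(v,w)=\max(v,w)/\gcd(v,w)$, we have
$$\mu(B_v)=2\delta,\qquad \mu(B_v\cap B_w)=2\delta/H(v,w).$$
For a finite set $W$ define
$$\rho(W)=2\delta|W|-\mu\Big(\bigcup_{w\in W}B_w\Big)=\int\Big(\sum_{w\in W}1_{B_w}-1\Big)_+d\mu .$$
This is monotone in $W$. Write $\rho=\rho(V)$ and $M=\sum_{v\in V}1_{B_v}$. If we keep only the longest interval at each centre, the total length is $\lambda-\rho$. So if $V$ covers, then
$$\rho\le\lambda-1.\tag{1}$$

### Two kernels

For an ordered pair $(v,w)$ of positive integers put $g=\gcd(v,w)$ and $h=g/(vw)$. The difference between the centre of a $w$-interval and that of a $v$-interval is a multiple of $h$. Each multiple occurs exactly $g$ times per period. In units of $h$, the $v$-intervals and the $w$-intervals have radii
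$$a=\delta w/g\quad\text{and}\quad b=\delta v/g,\qquad\text{with}\quad ghab=\delta^2 .$$
For $a,b>0$ and $J_k=[k-b,k+b]$, define
$$N(a,b)=\frac1{4ab}\sum_{k\ne0}\big|[-a,a]\cap J_k\big|,\qquad N^*(a,b)=\max\{N(a,b),\,N(a,b/2)\},$$
$$P(a,b)=\frac1{2ab}\sum_{k\in\mathbb Z}\big|\{u\in[0,a]: u\notin J_k,\ u+a\in J_k\}\big| .$$
We write $N[v,w]$, $N^*[v,w]$ and $P[v,w]$ for the values at the radii of $(v,w)$.

If $(x,u)$ is uniform in $B_v$, then $2\delta N[v,w]$ is the expected number of $w$-intervals that contain $x+u$ and are not centred at $x$. The kernel $P$ measures abutting.

**Lemma 3.** If $V$ covers, then $4\delta^2\sum_{v,w\in V}P[v,w]\ge 2-\lambda+\rho$.

*Proof.* Keep only the longest interval at each centre. Let $\Phi(t)\ge1$ count the kept intervals containing $t$. Its mean is $\lambda-\rho$.

Consider pairs $(I,t)$, where $I$ is a kept interval with centre $x$ and radius $r$, and $t\in(x,x+r]$. They have total measure $(\lambda-\rho)/2$. Call $(I,t)$ *bad* if some kept interval contains both $t$ and $t+r$. Since $t+r\notin I$, an interval reaching furthest to the right among those containing $t$ does not form a bad pair with $t$. Thus each $t$ is in at most $\Phi(t)-1$ bad pairs, and the bad pairs have measure at most $\lambda-\rho-1$.

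For every other pair, some interval contains $t+r$ but not $t$. These pairs have measure at most $\sum_{v,w}gh\cdot2ab\,P[v,w]=2\delta^2\sum_{v,w}P[v,w]$. Hence $2\delta^2\sum P[v,w]\ge1-(\lambda-\rho)/2$. ∎

### Formulas

Let $\psi(z)=\{z\}(1-\{z\})=\|z\|(1-\|z\|)$. This function is even, subadditive, $1$-Lipschitz and at most $1/4$. Put
$$F_b(z)=\frac1{2b}\int_{-b}^b\{z+u\}\,du=\frac12-\frac{\psi(z+b)-\psi(z-b)}{4b}.$$
Then
$$|F_b(z)-\tfrac12|\le\frac{\psi(2b)}{4b}.\tag{2}$$
For $a\ge b$,
$$N(a,b)=N(b,a)=\frac1{2ab}\int_{-b}^b\lfloor a+u\rfloor\,du=1-\frac{F_b(a)}a.\tag{3}$$
So $N$ is continuous, and for all $a,b>0$,
$$1-\frac1{\max(a,b)}\le N(a,b)\le1,\qquad N(a/2,b/2)\le N(a,b).\tag{4}$$
The last inequality follows from $2\lfloor z/2\rfloor\le\lfloor z\rfloor$.

With $S=a+b$, define
$$\Sigma_r=\sum_{k\in\mathbb Z}(r-|k-S|)_+=r^2+\frac{\psi(S+r)+\psi(S-r)}2-\psi(S)\le r^2+\psi(r).\tag{5}$$
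The identity holds because $\psi''$ is $-2$ plus a mass $2$ at each integer.

Up to endpoints, $\{u:u\notin J_k,\ u+a\in J_k\}$ is the interval of length $\min(a,2b)$ starting at $k-S$. Therefore
$$P(a,b)=\frac{\Sigma_a}{2ab}\quad(a\le2b),\qquad P(a,b)=1+\frac{F_b(a)-F_b(2a)}a\quad(a\ge2b).\tag{6}$$

## 3. A joint upper bound

**Lemma 4.** Let $a\ge b>0$ and $T=P(a,b)+P(b,a)+\frac12N^*(a,b)+\frac12N^*(b,a)$. Then
$$T\le\frac{(a+b)^2}{2ab}\quad(a\le2b),\qquad T\le2+\max\Big(\frac b{2a},\frac18\Big)\quad(a\ge2b).$$

*Proof.* **Case I: $a\le2b$.** By (6), we must show that
$$2abT=\Sigma_a+\Sigma_b+abN^*(a,b)+abN^*(b,a)\le S^2 .$$

*Suppose $S\le1$.* Both $N^*$ terms vanish. For $r\in\{a,b\}$ we have $\Sigma_r=(r+S-1)_+\le rS$, which suffices.

*Suppose $1\le S\le2$.* Then $b\le1$, and
$$\Sigma_a=1-b+(a+S-2)_++(a+S-3)_+,\qquad \Sigma_b=(1-a)_++(b+S-2)_+ .$$
Only $k=\pm1$ contribute to the $N$ terms, so
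$$abN(a,b)\le\tfrac{S-1}2,\quad abN(a,\tfrac b2)\le(a+\tfrac b2-1)_+,\quad abN(b,\tfrac a2)\le(b+\tfrac a2-1)_+ .$$
Hence $abN^*(a,b)+abN^*(b,a)\le S-1+\frac12(a-1)_+$, and
$$2abT\le1+\tfrac32(a-1)_++(a+S-2)_++(b+S-2)_++(a+S-3)_+ .$$
For fixed $S$, the right side is nondecreasing in $a\in[S/2,2S/3]$. At $a=2S/3$ it is a convex function of $S$, with values $1,\frac32,\frac{23}6$ at $S=1,\frac32,2$. It is therefore at most $S$ on $[1,\frac32]$ and at most $4S-4$ on $[\frac32,2]$. Both bounds are at most $S^2$.

*Suppose $S\ge2$.* Then $a\ge1$ and $b\ge2/3$. By (2) and (3),
$$4xy\,(1-N(x,y))\ge D(2\min(x,y)),$$
where $D(r)=r-\psi(r)$ is nondecreasing. This gives
$$ab(1-N(a,b))\ge\tfrac5{18},\qquad ab(1-N(a,\tfrac b2))\ge\tfrac29,\qquad ab(1-N(b,\tfrac a2))\ge\tfrac12 .$$
So $abN^*(a,b)+abN^*(b,a)\le2ab-\frac29-\frac5{18}=2ab-\frac12$. By (5), $\Sigma_a+\Sigma_b\le a^2+b^2+\frac12$. Adding these finishes Case I.

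**Case II: $a\ge2b$.** When $b\le1/2$, the periodic function $F_b$ equals $z$ on $[b,1-b]$ and is linear on $[-b,b]$. In that range of $b$, therefore, $b\le F_b\le1-b$, $F_b(-z)=1-F_b(z)$, and
$$F_b(z)\le z+\tfrac12(1-z/b)_+\quad(0\le z\le1),\quad\text{with equality for } z\le\tfrac12.\tag{7}$$

We first check that $2F_b(a/2)\ge F_b(a)$. If $b\ge1/2$, this holds because $\frac38\le F_b\le\frac58$ by (2). If $b\le1/2$ and $\{a/2\}\ge1/2$, it holds because $F_b(a/2)\ge1/2$. In the remaining case it follows from (7).

By (3), then, $N^*(b,a)=N(a,b)$. Now (3) and (6) give
$$a(T-2)=Y+\tfrac12\big(F_b(a)-F_{b/2}(a)\big)_+,\qquad Y=\frac{\Sigma_b}{2b}-F_b(2a).\tag{8}$$

*Suppose $b\ge1/2$.* We have $2\psi(b)+\psi(2b)=4\|b\|-6\|b\|^2\le\frac23$. By (2), (5) and (8),
$$a(T-2)\le\frac b2-\frac12+\frac{3(2\psi(b)+\psi(2b))}{8b}\le\frac b2 .$$

*Suppose $b\le1/2$.* Now $\Sigma_b=(b-\|a+b\|)_+$. We claim that $Y\le b/2$. As a function of $a\in\mathbb R$, $Y$ is periodic and piecewise linear. Its slope can decrease only where $a\equiv-b$ or $2a\equiv b\pmod1$, so it suffices to check these points.

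- If $a\equiv-b$, then $Y=F_b(2b)-\frac12\le\min(2b,1-b)-\frac12\le\frac b2$.
- If $2a\equiv b$, then $F_b(2a)=b$ and $\Sigma_b\le(b-\|3b\|/2)_+$. This bound is zero for $b\le1/6$. For $b\ge1/6$ it is at most $3b^2$, since $b(1-3b)\le|1-3b|/2=\|3b\|/2$. Again $Y\le b/2$.

This proves the claim, and settles the case $F_b(a)\le F_{b/2}(a)$.

Otherwise (7) and the symmetry of $F_b$ show that $0<\{a\}<b$ and $F_b(a)-F_{b/2}(a)\le1/4$. Since $a\ge2b$, we have $a>1$. Also $\|a+b\|\ge\min(b,1-2b)$, so $\Sigma_b\le(3b-1)_+\le2b^2$ and $Y\le0$. Now (8) gives $T\le2+\frac18$. ∎

**Proposition 5.** For every $V$ of size $n$,
$$\sum_{v,w\in V}\Big(P[v,w]+\tfrac12N^*[v,w]\Big)\le\frac{43}{40}n^2 .$$

*Proof.* By symmetrising and applying Lemma 4, the sum is at most $\sum_{v,w}\big(1+e(|\log_2(v/w)|)\big)$, where
$$e(s)=\frac{2^s+2^{-s}-2}4\quad(0\le s\le1),\qquad e(s)=\max\Big(\frac{2^{-s}}4,\frac1{16}\Big)\quad(s\ge1).$$
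Let $f=1_{[0,1)}-2\cdot1_{[1,2)}+1_{[2,3)}$ and $\chi(s)=\int f(z)f(z+s)\,dz$. The even function $\chi$ is linear between consecutive integers. It takes the values $6,-4,1$ at $0,1,2$, and vanishes on $[3,\infty)$.

The function $e$ is convex between consecutive integers, so checking the integers shows that $e\le(6-\chi)/80$. Finally,
$$\sum_{v,w}\chi(\log_2(v/w))=\int\Big(\sum_vf(z+\log_2v)\Big)^2dz\ge0 .$$
The sum is therefore at most $(1+\frac6{80})n^2$. ∎

## 4. A structure theorem

Fix $\gamma\in(0,1)$. Call $(v,w)$ *close* if $H(v,w)\le2n/\gamma$, and *far* otherwise. A far pair has $\max(a,b)>1/\gamma$, so by (4),
$$N^*[v,w]\ge1-\gamma\qquad\text{for far pairs.}\tag{9}$$

Put $Q(v,w)=vw/\gcd(v,w)^2$. We use three published results.

**(GW1)** If $A\subset[X,2X]$ and $B\subset[Y,2Y]$ are sets of positive integers, then the number of pairs in $A\times B$ with $Q\le T$ is $O((|A||B|)^{3/5}T^{2/5})$.

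This is [7, Theorem 1.1] with $\varepsilon=1/2$. To obtain this form, multiply both sets by a large integer and take $D=\frac12\sqrt{XY/T}$ there.

**(GW2)** Let $\pi$ be a finitely supported probability measure on $\mathbb Z^2$. Suppose $\pi(i,j)\le\theta^{|i-j|}(\alpha_i\beta_j)^{3/5}$, where $\theta\le4/5$ and $\alpha,\beta$ are probability vectors. Then for some $k$, the set $\{|i-k|+|j-k|\ge2\}$ has measure $O(\theta^3)$.

This is [7, Lemma 2.1] with $\varepsilon=1/2$.

**(E)** The density of the integers having a divisor in $(y,2y]$ tends to $0$ as $y\to\infty$ (Erdős [5]).

A *$K$-block* is a set
$$\{Lr/s:\ r,s\in\mathbb N,\ r\le D_1,\ s\le D_2\},\qquad L\in\mathbb Q_{>0},\quad D_1D_2\le Kn .$$

**Lemma 6.** There is $K=K(\gamma)$ with the following property. If $|A|,|B|\le n$ and $A\times B$ contains at least $\gamma n^2$ close pairs, then some $K$-block contains at least $n/K$ elements of $A$.

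*Proof.* Implied constants may depend on $\gamma$.

We use the following observation twice. Suppose that $A$ and $B$ are partitioned into classes indexed by $\mathbb Z^d$, with $d=O(1)$. Consider a set of $\gg n^2$ pairs, of which $e_{ij}$ lie in $A_i\times B_j$, and suppose that
$$e_{ij}\ll(|A_i||B_j|)^{3/5}n^{4/5}2^{-2|i-j|_1/5}.\tag{10}$$
By Cauchy–Schwarz,
$$\sum e_{ij}^{5/6}\ll n^{2/3}\sum(|A_i||B_j|)^{1/2}2^{-|i-j|_1/3}\ll n^{5/3}.$$
Hence some $e_{ij}\gg n^2$.

First partition into dyadic ranges. A close pair in $[2^i,2^{i+1})\times[2^j,2^{j+1})$ has $Q\ll n^22^{-|i-j|}$, so (GW1) gives (10). We may thus assume that $A$ and $B$ each lie in a dyadic range, and that the number $e(A,B)$ of close pairs is $\gg n^2$.

Replace $A,B$ by nonempty subsets maximising $e(A,B)/(|A||B|)^{3/5}$. This ratio is $\gg n^{4/5}$. Since $e(A,B)\le|A||B|$, we still have $e(A,B)\gg n^2$.

For a prime $p$, let $\alpha_i$ and $\beta_j$ be the proportions of $A$ and $B$ with $p$-adic valuations $i$ and $j$. Let $\pi_p(i,j)$ be the corresponding proportion of close pairs. We have $Q(v/p^i,w/p^j)=p^{-|i-j|}Q(v,w)$ for such pairs. So maximality and (GW1) give
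$$\pi_p(i,j)\le\min\big(1,\,C p^{-2|i-j|/5}\big)(\alpha_i\beta_j)^{3/5},\qquad 1\le C\ll1 .$$
For large $p$, (GW2) applies with $\theta=Cp^{-2/5}$. It gives $k_p$ such that all but a proportion $O(p^{-6/5})$ of close pairs have $\nu_p(v)=k_p$ or $\nu_p(w)=k_p$. Take $k_p=0$ if $p$ divides no element.

For a large enough constant $p_0$, at least half of the close pairs have this property for every $p>p_0$. Call these pairs *good*.

Now partition $A$ and $B$ by their valuations at the primes up to $p_0$. Again (GW1) gives (10), so one pair of classes contains $\gg n^2$ good pairs. In these classes write $v=Lr/s$ and $w=L'r'/s'$, with $r/s$ and $r'/s'$ in lowest terms. Here $L$ and $L'$ have valuation $k_p$ at each $p>p_0$, and the valuations of their respective classes at $p\le p_0$. A good pair satisfies
$$rs\,r's'\le Q(v,w)\ll n^2 .$$

If $Lr/s\in[X,2X]$ and $rs\le T$, then $r\le(2XT/L)^{1/2}$ and $s\le(LT/X)^{1/2}$. The product of these two bounds is less than $2T$. The same holds for $w$, so at most $2cn$ elements $w$ have $r's'\le cn$.

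For a small constant $c$, discarding those $w$ leaves $\gg n^2$ good pairs. Thus $\gg n$ elements $v$ have $rs\ll n$. By the bounds just given, they lie in an $O(1)$-block. ∎

**Proposition 7.** Consider any sequence of sets $V$ with $n=|V|\to\infty$. Along a subsequence there are a constant $K$ and partitions $V=Z\cup R\cup U_1\cup\dots\cup U_k$ such that:

1. $\mu\big(\bigcup_{v\in Z}B_v\big)=o(1)$;
2. $U_i\subset\{L_i,2L_i,\dots,KnL_i\}$ for some positive integer $L_i$;
3. at most $3\gamma n^2$ close pairs in $(V\setminus Z)^2$ fail to lie in some $U_i^2$.

*Proof.* Start with $R=V$. While $R\times V$ contains at least $\gamma n^2$ close pairs, remove from $R$ the part of a block supplied by Lemma 6. This stops after boundedly many steps. At most $2\gamma n^2$ close pairs then involve $R$.

Pass to a subsequence on which the number of blocks is constant, and for each block $D_2$ either is bounded or tends to infinity. Let $Z$ be the union of the removed parts with $D_2\to\infty$.

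To prove (1), consider one such part and fix $\theta>0$. Its elements with $s\le\theta D_2$ have boxes of total measure at most $2\delta\theta D_1D_2=O(\theta)$. By (E), the integers with a divisor in $(\theta D_2,D_2]$ have density $d=o(1)$. For fixed $r$, all centres of the other elements $Lr/s$ are such integers divided by $Lr$. There are at most $Lrd$ of these centres per period, and the radii are at most $\delta D_2/(Lr)$. Summing over $r$ gives measure at most $2\delta D_1D_2d=o(1)$. Since $\theta$ is arbitrary, (1) follows.

Each remaining part lies in a progression $\{L,2L,\dots,O(n)L\}$ with $L$ rational. Pass to a subsequence on which each ratio of two such $L$ either is constant or has height tending to infinity. Merge the parts with constant ratio, and call the resulting sets $U_i$. Each lies in a progression of the same kind, with difference $L_i$, and $L_i/L_j$ has height tending to infinity for $i\ne j$.

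Write $L_i/L_j=r/s$ in lowest terms. For $m,m'=O(n)$,
$$H(L_im,L_jm')\ge\frac{\max(rm,sm')}{\gcd(r,m')\gcd(s,m)\gcd(m,m')} .$$
The mean of $\gcd(r,\cdot)$ on an initial interval is at most the divisor count $\tau(r)$. So for fixed $y$, all but $O(n^2/y)$ pairs have $m,m'\ge n/y$ and denominator at most $y^3\tau(r)\tau(s)$. These pairs are eventually far, because $\max(r,s)/(\tau(r)\tau(s))\to\infty$. Hence $U_i\times U_j$ contains $o(n^2)$ close pairs, which proves (3).

Finally, $U_i$ consists of integers, so we may replace $L_i$ by its numerator. This gives (2). ∎

## 5. Many intervals overlap

**Lemma 8.** Let $E_1,\dots,E_k$ be increasing events in finitely many independent real random variables. If each has probability at most $1/2$, then the probability that exactly one occurs is at most $1/2$.

*Proof.* Let $\alpha$, $\beta$ and $c_i$ be the probabilities that at least two events occur, that none occurs, and that only $E_i$ occurs. Gladkov [6] proved that, for any increasing events,
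$$G(\alpha,\beta,c_1,\dots,c_k):=\alpha\beta-\sum_{i<j}c_ic_j\ge0.\tag{11}$$
The case $k=2$ is Harris's inequality.

We recall the proof, by induction on the number of variables. With no variables, $G=0$. Let $\pi_x$ be the vector of probabilities conditional on the last variable being $x$, and let $x'$ be an independent copy of $x$. As $G$ is a quadratic form,
$$G(\mathbb E\pi_x)=\mathbb E\,G(\pi_x)-\tfrac12\mathbb E\,G(\pi_x-\pi_{x'}).$$
Raise the last variable from one value to another. Let $s_i$ be the probability of passing from "none" to "only $E_i$", and $t_i$ that of passing from "only $E_i$" to "at least two". The change $\Delta$ satisfies $\Delta c_i=s_i-t_i$, $\Delta\alpha\ge\sum t_i$ and $\Delta\beta\le-\sum s_i$. Hence
$$G(\Delta)\le-\sum_is_i\sum_jt_j+\sum_{i\ne j}s_it_j\le0,$$
and (11) follows.

Now put $c=\sum c_i$. Suppose that for some $i$ the union of the other events has probability $p'\le1/2$. With $p=\Pr(E_i)$, Harris's inequality gives $c\le p+p'-2pp'\le1/2$.

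Otherwise $c_i<m:=\frac12-\beta$ for all $i$. If $c>1/2$, then $\alpha<m<c$ and $\sum c_i^2\le m^2+(c-m)^2$. It follows that
$$\sum_{i<j}c_ic_j\ge m(c-m)>m\beta\ge\alpha\beta,$$
contradicting (11). ∎

For any positive integer $q$, let $\omega(q)$ be the proportion of $B_q$ on which $M\ge2$.

**Lemma 9.** Suppose that $V$ covers. For every positive integer $q$ there is $\tilde q\in\{q,2q\}$ with
$$2\delta\sum_{w\in V}N[\tilde q,w]\ge\tfrac12-\omega(q).$$

*Proof.* If $M(x,u)=0$, then $x+u$ is covered by an interval not centred at $x$. So it suffices to show that $M=0$ on a proportion at least $\frac12-\omega(q)$ of $B_{\tilde q}$.

For a uniform point $(j/\tilde q,u)$ of $B_{\tilde q}$, the variables $-|u|$ and $\nu_p(\gcd(j,\tilde q))$, for $p\mid\tilde q$, are independent. The point lies in $B_w$ exactly when $\tilde q/\gcd(\tilde q,w)$ divides $j$ and $|u|\le\delta/w$. This is an increasing event of probability $1/H(\tilde q,w)$.

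If $q\notin V$, take $\tilde q=q$. All these probabilities are at most $1/2$, and Lemma 8 gives the claim.

If $q\in V$, take $\tilde q=2q$ and let $E=\bigcup_{w\in V\setminus\{q\}}B_w$. The half of $B_{2q}$ with $j$ even is $B_{2q}\cap B_q$, which is also half of $B_q$. On this half, $E$ implies $M\ge2$. By Harris's inequality,
$$\Pr(E\mid j\text{ odd})\le\Pr(E\mid j\text{ even})\le2\omega(q).$$
Hence $\Pr(M=0)\ge\frac12(1-2\omega(q))$. ∎

We will apply this with $q$ close to $v/2$, but with the same small prime factors as $v$.

**Lemma 10.** Fix $K$ and $\gamma$, let $n$ be large, and let $U\subset\{L,2L,\dots,KnL\}$. There are positive integers $q_v$, for $v\in U$, such that:

1. for all but $\gamma n^2$ pairs $(v,w)\in U^2$, both $N[q_v,w]$ and $N[2q_v,w]$ are at most $N^*[v,w]+\gamma$;
2. every measurable set $E$ satisfies $\sum_{v\in U}\mu(B_{q_v}\cap E)\le2\mu(E)+\rho(U)+\gamma$.

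*Proof.* Let $y$ be a large constant depending on $K$ and $\gamma$. Call an integer *smooth* if all its prime factors are at most $y$. Let $u_1<u_2<\cdots$ be the positive integers with no prime factor at most $y$. Each positive integer is uniquely $m=su_j$ with $s$ smooth. Define
$$m^*=su_{\lceil j/2\rceil},\qquad q_{Lm}=Lm^* .$$
The map $m\mapsto m^*$ is two-to-one, commutes with multiplication by smooth numbers, and satisfies $m^*\le m$.

The set of the $u_j$ is periodic, so $m^*=m/2+O_y(s)$. The reciprocals of the smooth numbers have a finite sum, so $s\le\sqrt n$ for all but $o(n)$ integers $m\le Kn$.

(1) All but $O(K^2n^2/y)+o(n^2)$ pairs $m,m'\le Kn$ satisfy
$$m,m'\ge n/y,\qquad \gcd(m,m')\le y,\qquad \gcd(m^*,m')\le y,\qquad m^*=m/2+O_y(\sqrt n).$$
For such a pair the two gcds are smooth, and hence equal. The radii $(a,b)$ of $(v,w)=(Lm,Lm')$ lie in a fixed compact subset of $(0,\infty)^2$.

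Up to $o(1)$, the radii of $(q_v,w)$ are $(a,b/2)$, and those of $(2q_v,w)$ are $(a,b)$ or $(a/2,b/2)$. The claim follows from (4) and the continuity of $N$.

(2) Let $d(x)$ be the order of $Lx$ in $\mathbb Q/\mathbb Z$. For $c\mid m$, the part of $B_{Lm}$ with $d(x)=m/c$ has measure $2\delta\varphi(m/c)/m$.

For $Lm\in U$, call $(m,c)$ *primary* if $m$ is the least element of $U/L$ divisible by $m/c$. Keeping the longest interval at each centre shows that
$$\rho(U)=2\delta\sum_{(m,c)\text{ not primary}}\frac{\varphi(m/c)}m .$$
For each primary $(m,c)$ with $c$ smooth, mark the part of $B_{Lm^*}$ on which $d(x)=m^*/c=(m/c)^*$. A primary pair is determined by $m/c$. So every point lies in at most two marked parts, and the marked parts contribute at most $2\mu(E)$.

Write $m=su$ and $m^*=su^*$, with $s$ the smooth part. Since $\sum_{c\mid s}\varphi(s/c)=s$, the unmarked proportion of $B_{Lm^*}$ is at most
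$$1-\frac{\varphi(u^*)}{u^*}+\sideset{}{'}\sum_{c\mid s}\frac{\varphi(s/c)}s\ \le\ \Big(1-\frac{\varphi(u^*)}{u^*}\Big)+\Big(1-\frac{\varphi(u)}u\Big)+\sideset{}{'}\sum_{c\mid s}\frac{\varphi(m/c)}m,$$
where the primed sums run over non-primary pairs. Summed over $m\le Kn$, the two bracketed terms give at most $3Kn\sum_{p>y}p^{-2}$. The unmarked parts therefore have total measure at most $\rho(U)+O(K/y)$. ∎

### Proof of Theorem 1

Let $\lambda=21/20$, and suppose that there are covering sets $V$ with $n\to\infty$. Fix a small $\gamma>0$ and apply Proposition 7. Let $U$ be the largest $U_i$, or the empty set if there is none. Put $z=2\delta|Z|$. Below, $n$ is large and the constants in $O(\gamma)$ are absolute.

By Proposition 7(1), $\rho(V\setminus Z)=\rho-z+o(1)$. Consequently both $\rho(U)$ and $\mu(M\ge2)$ are at most $\rho-z+o(1)$. Lemma 10(2) with $E=\{M\ge2\}$ gives
$$2\delta\sum_{v\in U}\omega(q_v)\le3(\rho-z)+O(\gamma).\tag{12}$$

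Apply Lemma 9 to each $q_v$. By Lemma 10(1), Proposition 7(3), (4) and (9),
$$N[\tilde q_v,w]\le N^*[v,w]+\gamma$$
for all but $O(\gamma n^2)$ pairs in $U\times(V\setminus Z)$. For the exceptional pairs, and for $w\in Z$, use $N\le1$. Together with (12), this yields
$$4\delta^2\sum_{v\in U}\sum_{w\in V}N^*[v,w]\ge2\delta|U|\big(\tfrac12-z\big)-3(\rho-z)-O(\gamma).$$

Every other $U_i$ has at most $n/2$ elements. Put $V'=V\setminus(Z\cup U)$. Proposition 7(3) and (9) give
$$4\delta^2\sum_{v\in V'}\sum_{w\in V}N^*[v,w]\ge2\delta|V'|\big(\tfrac\lambda2-z\big)-O(\gamma).$$
Now $(\lambda-z)(\frac12-z)+3z\ge\lambda/2$. Adding the last two displays therefore gives
$$4\delta^2\sum_{v,w\in V}N^*[v,w]\ge\frac\lambda2-3\rho-O(\gamma).$$

Combining this with Lemma 3, Proposition 5 and (1), we obtain
$$\frac{43}{40}\lambda^2\ \ge\ 2-\lambda+\rho+\frac\lambda4-\frac32\rho-O(\gamma)\ \ge\ \frac52-\frac54\lambda-O(\gamma).$$
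Letting $\gamma\to0$ gives $43\lambda^2+50\lambda\ge100$. At $\lambda=21/20$ the left side is $99.9075$, a contradiction. ∎

## 6. Proof of Theorem 2

Suppose that the theorem fails. Then for some $\lambda\in[1,3/2)$ there is a sequence of covering sets $V$, with $n\to\infty$, such that for each fixed $K$ every progression $\{L,\dots,KnL\}$ contains $o(n)$ elements of $V$.

Fix $\gamma,\theta\in(0,1)$, apply Proposition 7, and put $W=V\setminus Z$. The intervals of $W$ cover measure $1-o(1)$, and $W^2$ contains at most $4\gamma n^2$ close pairs.

Put $r_v=\delta/v$ and $u_v=\min(r_v,c)$, where $c$ is chosen so that
$$\beta:=\sum_{v\in W}2vu_v=\min(1,2\delta|W|)=1-o(1).$$
For $t\in[1,1+\theta]$, enlarge all radii by the factor $t$, and let $A(t)$ be the measure of the union in $\mathbb R/\mathbb Z$. The function $A$ is nondecreasing and piecewise linear, with $1-o(1)\le A\le1$.

Choose a minimal subfamily with the same union. No chosen interval contains another, and no point lies in three of them. So $A(t)$ is their total length minus the overlaps of consecutive intervals.

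Split the length of each chosen $v$-interval into $2t(r_v-u_v)$ and a charge $tu_v$ at each end. The first parts sum to at most $t(\lambda-\beta)$. For almost every $t$, the charges at boundary points of the union sum to at most $tA'(t)$, since such an end moves at speed $r_v\ge u_v$. All other ends are paired by the overlaps. Thus, with $g$ and $h$ as in §2,
$$A(t)\le t(\lambda-\beta)+tA'(t)+\sum_{v,w\in W}g\sum_{k\ge1}t\,\kappa_{v,w}(kh/t).\tag{13}$$
Here
$$\kappa_{v,w}(d)=\big(u_v+u_w-(r_v+r_w-d)\big)_+\quad\text{for }|r_v-r_w|<d\le r_v+r_w,$$
and $\kappa_{v,w}=0$ elsewhere. Considering the cases $\min(r_v,r_w)\ge c$ and $\min(r_v,r_w)<c$ separately shows that $\int\kappa_{v,w}=2u_vu_w$.

Integrate the $(v,w)$ term of (13) over $t$, substituting $d=kh/t$ and using $g=vwh$. The result is at most
$$(1+\theta)^2vw\int\kappa_{v,w}(d)J(d)\,dd,$$
where
$$J(d)=\frac hd\,\#\{k:d\le kh\le(1+\theta)d\}\le\min\Big(2,\ \theta+\frac hd\Big).$$

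Each close pair contributes $O(\delta^2)$, for a total of $O(\gamma)$.

A far pair has $h\le\gamma(r_v+r_w)$. So $J(d)\le\theta+\sqrt\gamma$ whenever $d\ge\sqrt\gamma\,(r_v+r_w)$. Smaller values of $d$ carry at most a proportion $\sqrt\gamma$ of $\int\kappa_{v,w}$, because $\kappa_{v,w}$ is nondecreasing on $(0,r_v+r_w]$. A far pair therefore contributes at most
$$(1+\theta)^2(\theta+3\sqrt\gamma)\cdot2vw\,u_vu_w .$$

We have $\sum_{v,w}2vw\,u_vu_w=\beta^2/2$ and $\int_1^{1+\theta}A'(t)\,dt=o(1)$. Averaging (13) over $t$ and letting $n\to\infty$ gives
$$1\le(1+\theta)(\lambda-1)+\tfrac12(1+\theta)^2+O(\sqrt\gamma/\theta).$$
Let $\gamma\to0$ and then $\theta\to0$. We obtain $\lambda\ge3/2$, a contradiction. ∎
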